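\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Ln}{\mathcal{L}}
\newcommand{\Hs}{\mathcal{H}^s}
\newcommand{\K}{\mathcal{K}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\x}{\mathbf{x}}
\newcommand{\y}{\mathbf{y}}
\newcommand{\z}{\mathbf{z}}
\newcommand{\p}{\mathbf{p}}
\newcommand{\hp}{\hat{\mathbf{p}}}
\newcommand{\tx}{\tilde{\mathbf{x}}}
\newcommand{\bj}{\mathbf{j}}
\DeclareMathOperator{\vol}{vol}

\title{\textbf{Sharp Jarn\'ik type theorems for divergence on affine subspaces}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
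\noindent For affine subspaces of a given Diophantine type, and also with no Diophantine hypothesis, we find an optimal series whose divergence forces the $\psi$-approximable points to have full Hausdorff $s$-measure. We then give a necessary and sufficient condition on the subspace for the classical series to suffice for every inhomogeneous shift. For irrational hyperplanes, and $s$ less than their dimension, this condition is necessary already in the homogeneous problem. As a consequence we obtain the least possible local Hausdorff dimension of the $\psi$-approximable points, for every type and every lower order of $\psi$.
\end{abstract}

\section{Introduction}

Let $\psi:\N\to(0,\infty)$ be decreasing, by which we always mean non-increasing. For $\gamma\in\R^d$ put
\[
W(\psi,\gamma)=\{\y\in\R^d:\|q\y-\gamma\|<\psi(q)\text{ for infinitely many }q\in\N\},\qquad W(\psi)=W(\psi,0).
\]
Here $|\cdot|$ is the sup norm and $\|\cdot\|$ is the corresponding distance to the integer points. The theorems of Khintchine and Jarn\'ik give the Lebesgue and Hausdorff measures of $W(\psi)$. Khintchine's theorem remains true on nondegenerate manifolds \cite{Ber,BY,BD}. On an affine subspace the answer depends on the arithmetic of the subspace.

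Let $1\le n<d$ and $m=d-n$. Up to a permutation of coordinates, an $n$-dimensional affine subspace has the form
\[
\Ln=\{\y(\x):\x\in\R^n\},\qquad \y(\x)=(\x,\tx A),\quad \tx=(1,\x),\quad A\in\mathrm{Mat}_{n+1,m}(\R).
\]
We say that $\Ln$, or $A$, is of \emph{type} $\omega$ if $\|A\bj\|\gg|\bj|^{-\omega}$ for all nonzero $\bj\in\Z^m$. By convention every subspace is of type $\infty$. Dirichlet's theorem forces $\omega\ge m/(n+1)$. A set $E$ has \emph{full $\Hs$-measure on $\Ln$} if $\Hs(E\cap B)=\Hs(B)$ for every ball $B$ of $\Ln$. For $0<s\le n$, a volume count suggests that $W(\psi)$ should have this property when
\begin{equation}\label{J}
\sum_{q=1}^\infty q^{n-s}\psi(q)^{m+s}=\infty .
\end{equation}
If that is so for all decreasing $\psi$, we call $\Ln$ of \emph{Jarn\'ik type for divergence at $s$}. For $s=n$ one speaks of Khintchine type for divergence.

Ram\'irez, Simmons and S\"uess \cite{RSS} proved the Khintchine property for coordinate subspaces of dimension at least two and conjectured it for all affine subspaces. Using counting estimates of Huang and Liu \cite{HL}, Alvey \cite[Theorems 1 and 2]{Alvey} treated general $s$ under a multiplicative condition on the last $n$ rows of $A$. His condition implies that $\Ln$ is of some type $\omega<\omega_s$, where
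\[
\omega_s=\frac{m+s}{n+1-s}.
\]
Huang \cite{Huang} showed that type $\omega<d=\omega_n$ suffices when $s=n$, and proved Jarn\'ik type refinements under hypotheses on the Diophantine exponents of $A$. For the power function $\psi(q)=q^{-\tau}$ with $1/d\le\tau<1/m$, the expected lower bound for the dimension holds on every subspace \cite{BLVV}.

We ask what is true beyond these hypotheses, and exactly which hypothesis \eqref{J} requires. Our first result assumes nothing about $\Ln$.

\begin{theorem}\label{T1}
Let $\Ln$ be any $n$-dimensional affine subspace of $\R^d$, let $0<s\le n$, and let $\psi$ be decreasing. Then $W(\psi)$ has full $\Hs$-measure on $\Ln$ if
\[
\sum_{q=1}^\infty q^{n-s}\psi(q)^{s+m(n+1-s)}=\infty .
\]
\end{theorem}

At the endpoint $s=n$ this is the statement conjectured in \cite{RSS}. For $s<n$ the exponent of $\psi$ is larger than in \eqref{J}, and this loss is unavoidable. Indeed, Theorem \ref{T1} is the case $\omega=\infty$ of the following sharp result.

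\begin{theorem}\label{T2}
Let $0<\omega\le\infty$ and $nm/(\omega+1)<s\le n$. Put
\[
b=1-\frac m{\omega+1}\in(0,1],\qquad M(Q,\delta)=\min\Bigl\{\frac Q\delta,\ (Q\delta^{m-1})^{1/b}\Bigr\}.
\]
\begin{enumerate}
\item[(i)] If $\Ln$ is of type $\omega$, $\psi$ is decreasing and
\begin{equation}\label{JM}
\sum_{q=1}^\infty\psi(q)^d\,M(q,\psi(q))^{n-s}=\infty,
\end{equation}
then $W(\psi)$ has full $\Hs$-measure on $\Ln$.
\item[(ii)] Suppose that $\omega\ge\omega_s$, and let $h(q)\to\infty$, however slowly. There are a subspace $\Ln$ of type $\omega$ and a decreasing $\psi$ with
\[
\sum_{q=1}^\infty h(q)\psi(q)^dM(q,\psi(q))^{n-s}=\infty\qquad\text{and}\qquad\Hs(W(\psi)\cap\Ln)=0 .
\]
\end{enumerate}
\end{theorem}

For finite $\omega$ we have $M(Q,\delta)=Q/\delta$ exactly when $Q\delta^\omega\ge1$. So the terms of \eqref{J} and \eqref{JM} agree as long as $\psi(q)\ge q^{-1/\omega}$.

We turn to the series \eqref{J} itself. Define
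\[
\Sigma_s(A)=\sum_{\bj\in\Z^m\setminus\{0\}}\frac1{|\bj|^{m+s}\,\|A\bj\|^{n+1-s}} .
\]
If some $\|A\bj\|$ vanishes, which means that $\Ln$ lies in a rational hyperplane, the sum is taken to be infinite. It is finite whenever $A$ is of some type $\omega<\omega_s$ (Lemma \ref{best}), and in particular under Alvey's hypothesis.

\begin{theorem}\label{T3}
Let $\Ln$ be any $n$-dimensional affine subspace of $\R^d$ and let $0<s\le n$.
\begin{enumerate}
\item[(i)] If $\Sigma_s(A)<\infty$, then $W(\psi,\gamma)$ has full $\Hs$-measure on $\Ln$ for every $\gamma\in\R^d$ and every decreasing $\psi$ satisfying \eqref{J}.
\item[(ii)] If $\Sigma_s(A)=\infty$, then $W(\psi,\gamma)\cap\Ln=\emptyset$ for some $\gamma\in\R^d$ and some decreasing $\psi$ satisfying \eqref{J}.
\end{enumerate}
\end{theorem}

For $\gamma=0$ and type $\omega<\omega_s$, part (i) overlaps with \cite{Alvey,Huang}. It is natural to ask whether the condition remains necessary when only $\gamma=0$ is allowed. The answer changes at $s=n+1-m$.

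\begin{theorem}\label{T4}
Let $0<s\le n$.
\begin{enumerate}
\item[(i)] Suppose that $s<n+1-m$ and that $\Ln$ lies in no rational hyperplane. Then $\Ln$ is of Jarn\'ik type for divergence at $s$ if and only if $\Sigma_s(A)<\infty$. When $\Sigma_s(A)=\infty$, there is a decreasing $\psi$ satisfying \eqref{J} for which $W(\psi)\cap\Ln$ is $\Hs$-null outside finitely many proper affine subspaces of $\Ln$.
\item[(ii)] If $s>n+1-m$, there is a subspace $\Ln$, lying in no rational hyperplane, which is of Jarn\'ik type for divergence at $s$ although $\Sigma_s(A)=\infty$.
\end{enumerate}
\end{theorem}

Rational hyperplanes are covered by Jarn\'ik's theorem in $\R^n$, so hyperplanes are now completely classified. At $s=n$ all of them are of Jarn\'ik type for divergence. At $0<s<n$, exactly the rational ones and those with $\Sigma_s(A)<\infty$ are. For $m\ge2$ we do not obtain a homogeneous classification in the range $n+1-m\le s<n$, nor for subspaces of rational hyperplanes when $s<n$.

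Finally, recall that the \emph{lower order} of $\psi$ is $\liminf_{q\to\infty}\log(1/\psi(q))/\log q$.

\begin{corollary}\label{C}
Let $m/(n+1)\le\omega\le\infty$ and $1/d\le\tau<\infty$. The least value of $\dim(W(\psi)\cap B)$, over all $\Ln$ of type $\omega$, all balls $B$ of $\Ln$ and all decreasing $\psi$ of lower order $\tau$, is
\[
n-\frac{d\tau-1}{1+\tau}\quad\text{if }\tau<\frac1\omega,\qquad\quad
n-\Bigl(1-\frac m{\omega+1}\Bigr)\frac{d\tau-1}{1-(m-1)\tau}\quad\text{if }\frac1\omega\le\tau<\frac1m .
\]
In the remaining case $\tau\ge\max\{1/\omega,1/m\}$, the set $W(\psi)\cap B$ can be empty.
\end{corollary}

Thus the lower bound of \cite{BLVV} does not extend from $q^{-\tau}$ to all decreasing functions of lower order $\tau$. On nondegenerate manifolds it does, for $\tau$ near $1/d$ \cite{Ber,BD}.

Below, balls are closed sup norm balls, and $tF$ is the ball concentric with $F$ of radius $t\,r(F)$. Implied constants may depend on $d$, $s$, $\omega$ and $A$. We use the theorems of Minkowski, and Mahler's theorem on the successive minima of dual lattices, as in \cite[Chapter VIII]{Cassels}. By Vitali's lemma we mean that a finite family of balls has a disjoint subfamily whose triples cover its union. Since $\x\mapsto\y(\x)$ is bi-Lipschitz, we may work in $\R^n$.

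\section{Indexing of rational points and scales}

We index the shifted rational points near $\Ln$ by the set
\[
\Lambda_\gamma=\{(\hp,\z):\ \hp=(q,\p),\ \z=\hp A-\mathbf r,\ q\in\Z,\ (\p,\mathbf r)\in\Z^d+\gamma\}\subset\R^{n+1}\times\R^m .
\]
This is a translate of the unimodular lattice $\Lambda=\Lambda_0$, whose dual is
\[
\Lambda^*=\{(\mathbf a-A\bj,\bj):\mathbf a\in\Z^{n+1},\ \bj\in\Z^m\}.
\]
Put $C_0=1+n|A|$. Since $q\tx A-\mathbf r=(0,q\x-\p)A+\z$, we have
\begin{equation}\label{transfer}
C_0^{-1}|q\y(\x)-(\p,\mathbf r)|\le\max\{|q\x-\p|,|\z|\}\le C_0|q\y(\x)-(\p,\mathbf r)| .
\end{equation}

We also need to pass between functions $\psi$ and sequences of scales $(Q,\delta)$. Let $g(Q,\delta)$ be either $Q^{n-s}\delta^{m+s}$ or $\delta^dM(Q,\delta)^{n-s}$, and put $u(Q,\delta)=Qg(Q,\delta)$. In both cases $g$ is continuous and non-decreasing in each variable, and doubling a variable changes $g$ by a bounded factor.

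\begin{lemma}\label{scales}
Let $\psi$ be decreasing with $\sum_q g(q,\psi(q))=\infty$, and let $C\ge1$. Put $\delta_k=2^{-k}$. There are a set $\K\subset\N$ and a non-decreasing sequence $Q_k\to\infty$ $(k\in\K)$ such that, with $u_k=u(Q_k,\delta_k)$,
\[
\psi(q)>C\delta_k\ \text{ for }q\le CQ_k,\qquad k^{-2}\le u_k\le1,\qquad\sum_{k\in\K}u_k=\infty .
\]
\end{lemma}

\begin{proof}
If $\psi\not\to0$, replace it by $c/\log(q+2)$ with $c$ small. So assume that $\psi\to0$, and let $Q_k'$ be the number of $q$ with $\psi(q)>C\delta_k$. The $q$ with $C\delta_k<\psi(q)\le2C\delta_k$ contribute $\ll_C u(Q'_k/C,\delta_k)$ to the series. Hence $\sum_k u(Q'_k/C,\delta_k)=\infty$. Let $Q_k$ be the smaller of $Q'_k/C$ and the solution of $u(Q,\delta_k)=1$, and discard the $k$ with $u_k<k^{-2}$. Then $Q_k\to\infty$, because $u_k\le Q_k^{n+1-s}\delta_k^{m+s}$.
\end{proof}

Write $\rho_k=(Q_k\delta_k^m)^{-1/n}$.

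\begin{lemma}\label{thin}
Suppose that $\sum_{k\in\K}u_k=\infty$ and that $Q_k\delta_k^m=u_k^a2^{ck}$ for $k\in\K$, with constants $a,c>0$. Then there are $k_1<k_2<\cdots$ in $\K$ with $\rho_{k_{i+1}}\le\rho_{k_i}/2$ and $\sum_iu_{k_i}=\infty$.
\end{lemma}

\begin{proof}
Let $k_1=\min\K$, and let $k_{i+1}$ be the first $k>k_i$ in $\K$ with $\rho_k\le\rho_{k_i}/2$. The indices skipped after $k_i$ satisfy $u_k\le2^{n/a}2^{-c(k-k_i)/a}u_{k_i}$, so together they contribute $\ll u_{k_i}$. Hence the process never stops and the selected series diverges.
\end{proof}

In the other direction, suppose that $Q_{i+1}\ge\frac32Q_i>0$ and $\delta_i\to0$. The \emph{step function} of these scales is $\psi(q)=\max\{\delta_i:Q_i\ge q\}$. It is decreasing. If $\sum_iu(Q_i,\delta_i)=\infty$, then summing over the ranges $\frac23Q_i<q\le Q_i$ shows that $\sum_qg(q,\psi(q))=\infty$. If $\y\in W(\psi,\gamma)$, then for infinitely many $i$ there is $1\le q\le Q_i$ with $\|q\y-\gamma\|<\delta_i$.

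\section{Counting problem}

Let $c_0=1/(d+2)$. For $R\ge1$ and $0<\delta\le1$ define
\begin{align*}
\mathcal P(R,\delta)&=\{(\hp,\z)\in\Lambda:|\hp|\le R,\ |\z|\le\delta\},\\
\mathcal J(R,\delta)&=\{\bj\in\Z^m\setminus\{0\}:|\bj|\le c_0/\delta,\ \|A\bj\|\le c_0/R\}.
\end{align*}
The first lemma is a version of the bound that Huang \cite{Huang} obtains from the large sieve.

\begin{lemma}\label{count}
If $|\bj|\ge H$ for all $\bj\in\mathcal J(R,\delta)$, then $\#\mathcal P(R,\delta)\ll R^{n+1}(\delta^m+H^{-m})$.
\end{lemma}

\begin{proof}
Majorize the indicator function of $[-1,1]^{d+1}$ by a Schwartz function whose Fourier transform is supported in $[-c_0/2,c_0/2]^{d+1}$. Poisson summation gives $\#\mathcal P(R,\delta)\ll R^{n+1}\delta^mD$, where $D$ counts the $(\xi,\bj)\in\Lambda^*$ with $|\xi|\le c_0/2R$ and $|\bj|\le c_0/2\delta$. Two such points have different components $\bj$, and the difference of these lies in $\mathcal J(R,\delta)$. So the components are $H$-separated, and $D\ll1+(\delta H)^{-m}$.
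\end{proof}

The next lemma shows that a very good dual approximation confines $\mathcal P(R,\delta)$ to a few thin slabs. The directions of the slabs do not depend on $R$.

\begin{lemma}\label{slab}
For each $\delta$ there is a list $\Xi(\delta)$ of $d+1$ vectors of norm one in $\R^{n+1}$ such that, for all $R\ge1$, $(\hp,\z)\in\mathcal P(R,\delta)$ and $\bj\in\mathcal J(R,\delta)$,
\[
\|A\bj\|\cdot\min_{\xi\in\Xi(\delta)}|\hp\cdot\xi|\le m\delta|\bj| .
\]
\end{lemma}

\begin{proof}
Let $U_R$ be the real span of the $(\xi,\bj)\in\Lambda^*$ with $|\xi|\le c_0/R$ and $|\bj|\le c_0/\delta$. The scalar product of such a vector with a point of $\mathcal P(R,\delta)$ is an integer of modulus less than one. So $U_R$ is orthogonal to $\mathcal P(R,\delta)$.

The spaces $U_R$ are nested, so there are at most $d+1$ distinct nonzero ones. In each of these that is not contained in $\{0\}\times\R^m$, choose $(\xi,\zeta)$ with $|\xi|=1$ and $|\zeta|$ minimal. Let $\Xi(\delta)$ list these $\xi$, padded arbitrarily. If $\bj\in\mathcal J(R,\delta)$ and $\|A\bj\|\ne0$, then the vector chosen in $U_R$ has $|\zeta|\le|\bj|/\|A\bj\|$. Moreover $|\hp\cdot\xi|=|\z\cdot\zeta|\le m\delta|\zeta|$.
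\end{proof}

We now bring in $\Sigma_s(A)$. Fix $\omega'$ with $m/(n+1-s)<\omega'<\omega_s$ and put $\beta=n+1-m/\omega'$, so that $s<\beta<n+1$. For $K\ge1$, call $(Q,\delta)$ \emph{$K$-good} if $Q>K$, $\delta<1/2$ and
\[
\|A\bj\|\ge\frac KQ\Bigl(\frac K{\delta|\bj|}\Bigr)^{\omega'}\qquad\text{whenever }0<|\bj|\le K/\delta .
\]

\begin{lemma}\label{good}
Suppose that $\Sigma_s(A)<\infty$, and take the scales of Lemma \ref{scales} for $g=Q^{n-s}\delta^{m+s}$. For every $K$, the sum of the $u_k$ over the $K$-good scales diverges. At a $K$-good scale, with $N=Q^{n+1}\delta^m$,
\begin{equation}\label{lowscale}
\#\mathcal P(R,2\delta)\ll N\bigl((R/Q)^{n+1}+K^{-m}(R/Q)^\beta\bigr)\qquad(R\ge1).
\end{equation}
\end{lemma}

\begin{proof}
If $\bj$ violates the condition at $(Q_k,\delta_k)$, then $\delta_k\le K/|\bj|$ and
\[
u_k\ll_K(\delta_k|\bj|)^{(\omega_s-\omega')(n+1-s)}\,|\bj|^{-m-s}\|A\bj\|^{-(n+1-s)} .
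\]
Summing over $k$ and then over $\bj$ gives $O_K(\Sigma_s(A))$. This proves the first claim. At a good scale, every $\bj\in\mathcal J(R,2\delta)$ has $|\bj|\ge K\delta^{-1}(R/Q)^{1/\omega'}$, and Lemma \ref{count} gives \eqref{lowscale}.
\end{proof}

\begin{lemma}\label{best}
Suppose that $\Ln$ lies in no rational hyperplane and that $\Sigma_s(A)=\infty$. There are nonzero $\bj_i\in\Z^m$ such that, with $h_i=|\bj_i|$, $e_i=\|A\bj_i\|$ and $w_i=h_i^{-m-s}e_i^{-(n+1-s)}$,
\[
e_{i+1}\le e_i/2,\qquad\|A\bj\|\ge e_i\ \text{ for }0<|\bj|\le h_i,\qquad\sum_iw_i=\infty .
\]
In particular $A$ is of no type $\omega<\omega_s$.
\end{lemma}

\begin{proof}
Start with the full sequence of best approximations. Thus $h_1=1$, the $h_i$ increase, the $e_i$ decrease to zero, and $\|A\bj\|\ge e_i$ for $0<|\bj|<h_{i+1}$. For $k\ge1$ let $i(k)$ be the least $i$ with $e_i\le2^{1-k}$. The vectors $\bj$ with $\|A\bj\|\le2^{-k}$, including $0$, are $h_{i(k)}$-separated. Since $s>0$, the sum of $|\bj|^{-m-s}$ over the nonzero ones is $\ll h_{i(k)}^{-m-s}$. Therefore
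\[
\Sigma_s(A)\ll\sum_k2^{k(n+1-s)}h_{i(k)}^{-m-s}\ll\sum_{i\in i(\N)}w_i .
\]
The $e_i$ with $i\in i(\N)$ lie in distinct intervals $(2^{-k},2^{1-k}]$. One of the two ways of keeping every second index gives the required sequence. Finally, type $\omega<\omega_s$ would make $w_i$ at most a constant times a positive power of $e_i$, and then $\sum w_i$ would converge.
\end{proof}

\section{Ubiquitous systems and Hausdorff content}

We use two transference theorems. In the second, $\Hs_\infty$ denotes Hausdorff content.

\begin{theorem}[Beresnevich and Velani {\cite[Theorem 2]{BV}}]\label{MTP}
Let $0<s\le n$ and $r_i\to0$. If $\limsup B(\x_i,r_i^{s/n})$ has full Lebesgue measure in $\R^n$, then $\Hs(B\cap\limsup B(\x_i,r_i))=\Hs(B)$ for every ball $B$.
\end{theorem}

\begin{theorem}[He {\cite[Theorem 2.4 and Corollary 2.6]{He}}]\label{content}
Let $0<s<n$, let $\Omega\subset\R^n$ be a ball, and let $V_1\supset V_2\supset\cdots$ be open. Suppose that for some $c>0$ we have $\Hs_\infty(V_i\cap B)\ge c\vol(B)$ for all $i$ and all balls $B\subset\Omega$. Then $\Hs(\Omega\cap\bigcap_iV_i)=\infty$.
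\end{theorem}

In a ubiquitous system \cite{BDV}, all balls of one generation have the same radius. We need a variant in which the radius may vary from point to point.

\begin{proposition}\label{ubiq}
Let $B\subset\R^n$ be a ball. For each $i$ let $\F_i$ be a finite family of balls, each meeting $B$, which together cover at least half of the volume of $B$. Suppose that the largest radius in $\F_i$ tends to zero, and that
\begin{equation}\label{nest}
r(F')\le2^{2+i-l}r(F)\qquad\text{whenever $i<l$ and $F\in\F_i$ meets $F'\in\F_l$.}
\end{equation}
If $0<t_i\le1$ and $\sum t_i^n=\infty$, then
$\vol\bigl(B\cap\limsup_i\bigcup_{F\in\F_i}t_iF\bigr)\ge c_n\vol(B)$, where $c_n>0$ depends only on $n$.
\end{proposition}

\begin{proof}
In this proof the constants depend only on $n$. Discard finitely many $i$, so that all the balls lie in $2B$. By Vitali's lemma, replace $\F_i$ by a disjoint subfamily of total volume $\asymp\vol(B)$. Then $E_i=\bigcup_{F\in\F_i}t_iF$ has volume $\asymp t_i^n\vol(B)$.

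Let $i<l$ and $F\in\F_i$. By \eqref{nest}, the balls of $\F_l$ that meet $t_iF$ lie in $(t_i+2^{3+i-l})F$. They are disjoint, so summing over $F$ gives
\[
\vol(E_i\cap E_l)\ll t_l^n(t_i^n+2^{i-l})\vol(B).
\]
With $S=\sum_{i\le I}t_i^n$, we obtain $\sum_{i,l\le I}\vol(E_i\cap E_l)\ll(S^2+S)\vol(B)$. The divergence Borel--Cantelli lemma of Chung and Erd\H{o}s gives $\vol(\limsup E_i)\gg\vol(B)$. Finally $\limsup E_i\subset B$.
\end{proof}

As in \cite{RSS,BLVV,Alvey}, the covering balls come from Minkowski's theorem. Suppose that $\delta<1$ and $\rho=(Q\delta^m)^{-1/n}<1$. For $\x\in\R^n$, let $q(\x)$ be the least $q\ge1$ for which some $(q,\p,\z)\in\Lambda$ satisfies
\begin{equation}\label{mink}
|q\x-\p|\le\rho,\qquad|\z|\le\delta .
\end{equation}
Together with $|q|\le Q$, these inequalities define a body of volume $2^{d+1}$. A nonzero lattice point in it has $q\neq0$. Hence $q(\x)\le Q$. The function $M$ enters through a lower bound.

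\begin{lemma}\label{least}
Let $\Ln$ be of type $\omega$, with $b$ and $M$ as in Theorem \ref{T2}, and let $B\subset\R^n$ be a ball. There is $\eta\in(0,1)$, independent of $Q$ and $\delta$, such that if $\rho\le\eta$ then $q(\x)\ge\eta\delta M(Q,\delta)$ on at least half of the volume of $B$.
\end{lemma}

\begin{proof}
Choose $\theta>0$, depending only on $B$ and $d$, so small that
\[
Z=\{\x\in B:|\tx\cdot\xi|\le\theta\text{ for some }\xi\in\Xi(\delta)\}
\]
has volume at most $\vol(B)/4$. Constants may now depend on $B$. Let $\eta\le\theta/2n$.

Suppose that $\x\in B\setminus Z$ and that \eqref{mink} holds with $1\le q<\eta\delta M$. Let $R$ be the power of two with $R/2<|\hp|\le R$. Then $R\asymp q$, and
\[
|\hp\cdot\xi|\ge q\theta-n\rho\gg R\qquad(\xi\in\Xi(\delta)).
\]
By Lemma \ref{slab}, every $\bj\in\mathcal J(R,\delta)$ has $\|A\bj\|\ll\delta|\bj|/R$. The type condition then gives $|\bj|\gg(R/\delta)^{1/(\omega+1)}$; for $\omega=\infty$ this just says $|\bj|\ge1$. So Lemma \ref{count} yields
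\[
\#\mathcal P(R,\delta)\ll R^{n+1}\bigl(\delta^m+(\delta/R)^{1-b}\bigr)
\]
for every $R$ that arises in this way. Each lattice point accounts for a set of $\x$ of volume $\ll(\rho/R)^n$. Summing over powers of two, the $\x$ in question have volume
\[
\ll\sum_{R\ll\eta\delta M}\Bigl(\frac RQ+\frac{(R/\delta)^b}{Q\delta^{m-1}}\Bigr)\ll\eta+\eta^b .
\]
This is at most $\vol(B)/4$ when $\eta$ is small.
\end{proof}

For small $s$, ubiquity is not available for Theorem \ref{T3}. Suppose for example that $n\ge2$ and $0\in\Ln$. If about $N$ rational points of height about $Q$ lie near a bounded piece of $\Ln$, then their projections $\p/q$ lie on $O(N/Q)$ lines through the origin. Balls of radius $N^{-1/n}$ about them then cover a negligible volume once $N=o(Q^n)$. We estimate Hausdorff content instead, using the following non-concentration result.

Fix a ball $\Omega\subset[-T,T]^n$ of diameter at most one, where $T\ge1$. For a scale $(Q,\delta)$ and a ball $B$, put $N=Q^{n+1}\delta^m$ and
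\[
X(B)=\{v=(q,\p,\z)\in\Lambda_\gamma:\ Q/2\le q\le Q,\ |\z|\le\delta,\ \x_v\in B\},\qquad\x_v=\p/q .
\]

\begin{proposition}\label{spread}
Let $0<s<n$ and let $B\subset\Omega$ be a ball. There are $\eta>0$ and $K\ge1$ such that, at every $K$-good scale, $X(B)$ has a subset $X'$ with
\[
\#X'\gg N\vol(B),\qquad\#\{v\in X':\x_v\in E\}\ll\eta^{-1}+Nr^s
\]
for all $r>0$ and all sets $E$ of diameter at most $r$. The implied constants may depend on $T$, but not on $B$, $\eta$, $K$ or the scale.
\end{proposition}

\begin{proof}
Let $\eta\le r(B)$ be a negative power of two, to be chosen later.

\emph{Large radii.} Rescale $\hp$ by $Q^{-1}$ and $\z$ by $\delta^{-1}$. The lattice $\Lambda$ then has covolume $1/N$. By goodness its dual has no nonzero vector of norm less than $K$, so by Mahler's theorem it has a fundamental parallelepiped of diameter $\ll1/K$. Let $D$ be a ball centred in $\Omega$ with radius in $[\eta,1]$. The rescaled region defining $X(D)$ is convex, has volume $\asymp\vol(D)$, and contains a ball of radius $\gg\eta$. So if $K\eta$ is large enough, then $\#X(D)\asymp N\vol(D)$.

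Write $X=X(B)$ and, for $v\in X$, put $\nu(v,r)=\#\{v'\in X:|\x_{v'}-\x_v|\le r\}$. We have shown that $\#X\asymp N\vol(B)$, and that there is a constant $C_1$ with $\nu(v,r)\le C_1Nr^s$ for all $r\ge\eta$.

\emph{Heavy points.} Put $\Theta(r)=4/\eta+C_1Nr^s$. Call $v\in X$ \emph{heavy} if $\nu(v,r)>\Theta(r)$ for some $r\in2^\Z$, and let $X'$ consist of the other points. Then $X'$ satisfies the required upper bound. It remains to show that at most half of the points of $X$ are heavy.

For heavy $v$, let $r_v<\eta$ be the largest such $r$ and put $\nu_v=\nu(v,r_v)$. By maximality,
\begin{equation}\label{doubling}
\nu(v,tr_v)\le\Theta(2tr_v)\le(2t)^s\nu_v\qquad(t\ge1).
\end{equation}
Split $[Q/2,Q]$ into $1/\eta$ equal intervals. One of them contains the coordinate $q$ of at least $\eta\nu_v\ge4$ of the points counted by $\nu_v$. Subtracting one of these points from the others gives at least $\eta\nu_v/2$ nonzero vectors $(q,\p,\z)\in\Lambda$ with
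\[
|q|\le\eta Q,\qquad|q\x_v-\p|\le2Qr_v,\qquad|\z|\le2\delta<1 .
\]
They satisfy $1\le|\hp|\le T|q|+2Qr_v\le(T+2)\eta Q$. Put $R_l=(T+2)2^{-l}\eta Q$. For some $l\ge0$, at least $\eta\nu_v/(4(l+1)^2)$ of these vectors have $R_l/2<|\hp|\le R_l$. Fix such an $l$, call it the \emph{class} of $v$, and say that these vectors are \emph{attached} to $v$.

If one vector is attached to two points $v,v'$ of class $l$, then $|q|\,|\x_v-\x_{v'}|\le2Q(r_v+r_{v'})$. Since $|\x_v-\x_{v'}|\le1$, this gives $|\hp|\,|\x_v-\x_{v'}|\le2(T+1)Q(r_v+r_{v'})$. Hence, with $t_l=2^{l+2}/\eta$, the balls $B(\x_v,t_lr_v)$ and $B(\x_{v'},t_lr_{v'})$ meet.

Apply Vitali's lemma to the balls $B(\x_v,t_lr_v)$ of class $l$. The selected points have disjoint sets of attached vectors, all lying in $\mathcal P(R_l,2\delta)$. By \eqref{doubling} and \eqref{lowscale}, the number of points in a nonempty class $l$ is at most
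\begin{align*}
\sum_{v\text{ selected}}(6t_l)^s\nu_v
&\ll\frac{(l+1)^2t_l^s}{\eta}\,\#\mathcal P(R_l,2\delta)\\
&\ll\frac{(l+1)^2N}{\eta}\Bigl((2^{-l}\eta)^{n+1-s}+K^{-m}(2^{-l}\eta)^{\beta-s}\Bigr).
\end{align*}
Summing over $l$, there are $\ll N(\eta^{n-s}+K^{-m}\eta^{-1})$ heavy points. This is at most $\#X/2$ if we choose first $\eta$ small and then $K$ large.
\end{proof}

\section{Proof of main theorems}

We begin with the statements of full measure.

\begin{proof}[Proof of Theorem \ref{T2}(i) and Theorem \ref{T1}]
Apply Lemma \ref{scales} with $g=\delta^dM^{n-s}$ and $C=C_0$. In terms of $P=Q\delta^m$,
\[
u(Q,\delta)=\min\bigl\{P^{n+1-s}\delta^{n-(m+1)(n-s)},\ P^{1+(n-s)/b}\delta^{n-(n-s)/b}\bigr\}.
\]
Solving for $P$ gives $Q_k\delta_k^m=\max\{u_k^{a_1}2^{c_1k},u_k^{a_2}2^{c_2k}\}$ with $a_1,a_2>0$. Here $c_2>0$, because $s>n(1-b)$. If $c_1\le0$, the second term is the larger for large $k$, since $k^{-2}\le u_k\le1$. Otherwise we pass to a divergent subseries on which the same term is always the larger. In either case Lemma \ref{thin} applies. After relabelling we have scales $(Q_i,\delta_i)$ with $\delta_i$ decreasing to zero, $\rho_{i+1}\le\rho_i/2$, $u_i\le1$ and $\sum u_i=\infty$.

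Fix a ball $B\subset\R^n$, take $\eta$ from Lemma \ref{least}, and let $i$ be large. Write $M_i=M(Q_i,\delta_i)$, and $q_i(\x)$ for $q(\x)$ at the $i$th scale. For each $\x\in B$ with $q_i(\x)\ge\eta\delta_iM_i$, choose a solution of \eqref{mink} with $q=q_i(\x)$ and put the ball $B(\p/q,\rho_i/q)\ni\x$ into $\F_i$. This family is finite and covers at least half of $B$.

To check \eqref{nest}, let $F=B(\p/q,\rho_i/q)$ come from the point $\x$, and suppose that it meets $F'=B(\p'/q',\rho_l/q')\in\F_l$ with $l>i$. If $q'\le q/4$, then
\[
|q'\x-\p'|\le2\rho_iq'/q+\rho_l\le\rho_i,\qquad|\z'|\le\delta_l\le\delta_i .
\]
This contradicts the minimality of $q$. So $q'>q/4$, and \eqref{nest} follows.

Let $t_i^n=\eta^{n-s}u_i$. For $q\ge\eta\delta_iM_i$ we have
\[
(t_i\rho_i/q)^n=\delta_i^s(\eta\delta_iM_i)^{n-s}q^{-n}\le(\delta_i/q)^s .
\]
Now list, over all $i$, the balls $B(\p/q,\delta_i/q)$ with $(q,\p,\z)\in\Lambda$, $1\le q\le Q_i$, $|\z|\le\delta_i$ and $|\p/q|\le i$. This list does not depend on $B$. By Proposition \ref{ubiq}, when every radius is raised to the power $s/n$ the limsup set fills a proportion at least $c_n$ of every ball. It therefore has full measure, by the Lebesgue density theorem. By Theorem \ref{MTP}, the limsup of the listed balls has full $\Hs$-measure.

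Let $\x$ be in this set. By \eqref{transfer}, for infinitely many $i$ there is $q\le Q_i$ with $\|q\y(\x)\|\le C_0\delta_i<\psi(q)$. Either infinitely many $q$ occur or $\y(\x)$ is rational. In both cases $\y(\x)\in W(\psi)$.

For Theorem \ref{T1} we may assume $\psi\le1$. Take $\omega=\infty$, so that $M(q,\psi(q))=q\psi(q)^{m-1}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}(i)]
Let $g=Q^{n-s}\delta^{m+s}$.

\emph{The case $s<n$.} Let $V_{q_0}$ be the open set of $\x$ such that $\|q\y(\x)-\gamma\|<\psi(q)$ for some $q\ge q_0$. Fix $\Omega$ and $B$ as in Proposition \ref{spread}, and take $\eta$ and $K$ from there. Apply Lemma \ref{scales} with $C=C_0$ and put $r_k=\delta_k/Q_k$. Then $r_l\le2^{k-l}r_k$ for $l>k$, and $u_k=N_kr_k^s$ with $N_k=Q_k^{n+1}\delta_k^m$. By Lemma \ref{good} there is a finite set $I$ of $K$-good indices with $Q_k\ge2q_0$, $r_k\le r(B)$ and $S=\sum_{k\in I}u_k\ge1/\eta$.

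For each $k\in I$, let $X'_k$ be given by Proposition \ref{spread}. For each $v\in X'_k$, spread a mass $r_k^s$ uniformly over $B(\x_v,r_k)$. Let $\mu$ be the sum of these measures. It has total mass $\gg S\vol(B)$, and by \eqref{transfer} it is supported in $V_{q_0}\cap2B$. If $E$ has diameter $r$, then
\[
\mu(E)\ll\sum_{k\in I}r_k^s\min\{1,r/r_k\}^n\bigl(\eta^{-1}+N_k\max\{r,r_k\}^s\bigr)\ll(\eta^{-1}+S)r^s\ll Sr^s .
\]
Here we used $0<s<n$ and the geometric decay of $r_k$. Hence $\Hs_\infty(V_{q_0}\cap2B)\gg\vol(B)$, uniformly in $B\subset\Omega$ and $q_0$. Theorem \ref{content} completes this case.

\emph{The case $s=n$.} Fix a ball $B$ and let $0<\eta<1$. Consider any $1$-good scale with $\rho<1$. By \eqref{lowscale}, the $\x\in B$ for which \eqref{mink} has a nonzero solution in $\Lambda$ with $|q|\le\eta Q$ have volume
\[
\ll_B\sum_{R\ll_B\eta Q}\#\mathcal P(R,\delta)(\rho/R)^n\ll_B\eta^{\beta-n},
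\]
where $R\geq1$ runs over powers of two. Fix $\eta$, independent of the scale, so that this is at most $\vol(B)/2$.

For any other $\x\in B$, the body defined by \eqref{mink} and $|q|\le\eta Q$ has volume $2^{d+1}\eta$ and first minimum greater than one. By Minkowski's second theorem its last minimum is at most $1/\eta$. So, with $C_2=(d+1)/\eta$, every translate of its $C_2$-fold dilate meets $\Lambda_\gamma$. Centring the dilate at $(d+2)Q\,(1,\x,0)$, we find $(q,\p,\z)\in\Lambda_\gamma$ with
\[
Q\le q\le(2d+3)Q,\qquad|\x-\p/q|\le C_2\rho/Q,\qquad|\z|\le C_2\delta .
\]

Now apply Lemma \ref{scales} with $C=(2d+3)C_0/\eta$, keep the $1$-good scales, and apply Lemma \ref{thin}, noting that $Q_k\delta_k^m=u_k2^{nk}$. After relabelling, the balls $B(\p/q,C_2\rho_i/Q_i)$ just found satisfy the hypotheses of Proposition \ref{ubiq} with $t_i=u_i^{1/n}/C_2$. The shrunken balls have radius $\delta_i/Q_i$, and on them $\|q\y(\x)-\gamma\|\le C\delta_i<\psi(q)$. So $\{\x:\y(\x)\in W(\psi,\gamma)\}$ fills a proportion at least $c_n$ of every ball, and has full measure.
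\end{proof}

Next we show that the condition on $\Sigma_s(A)$ is necessary. Call a positive sequence $(\phi_i)$ \emph{slow} if $\phi_i\to0$ and $\phi_{i+1}\ge\frac34\phi_i$. Given a divergent positive series and an exponent $a>0$, there is a slow sequence such that the series still diverges when its terms are multiplied by $\phi_i^a$.

\begin{proof}[Proof of Theorem \ref{T3}(ii)]
We use the classical obstruction to inhomogeneous approximation from Kronecker's theorem. If $\mathbf b\cdot\y\in\Z$ on $\Ln$ for some nonzero $\mathbf b\in\Z^d$, take $\gamma$ with $\mathbf b\cdot\gamma=1/2$ and $\psi(q)=1/\log(q+1)$.

Otherwise take $\bj_i$ from Lemma \ref{best}. Write $A\bj_i=(a_i,\mathbf a_i)+\xi_i$ with $(a_i,\mathbf a_i)\in\Z\times\Z^n$ and $|\xi_i|=e_i$. Put $\mathbf b_i=(-\mathbf a_i,\bj_i)$, so that $|\mathbf b_i|\ll h_i$ and $\mathbf b_i\cdot\y(\x)=a_i+\tx\cdot\xi_i$. Then
\begin{equation}\label{kron}
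\|\mathbf b_i\cdot\gamma\|\ll qe_i|\tx|+h_i\|q\y(\x)-\gamma\|\qquad(q\in\N).
\end{equation}
The sets $\Gamma_i=\{\gamma\in[0,1]^d:\|\mathbf b_i\cdot\gamma\|\ge1/4\}$ have volume $1/2$. If $\sum_iw_i\mathbf 1_{\Gamma_i}$ were finite everywhere, it would be bounded on a set of volume at least $3/4$. Integrating over that set would give $\sum w_i<\infty$. So we may fix $\gamma$ and pass to a subsequence with $\gamma\in\Gamma_i$ for all $i$ and $\sum w_i=\infty$.

Choose a slow sequence with $\sum\phi_i^{d+1}w_i=\infty$. The step function of the scales $(\phi_i/e_i,\phi_i/h_i)$ satisfies \eqref{J}. If $\y(\x)\in W(\psi,\gamma)$, then \eqref{kron} gives $1\ll\phi_i|\tx|$ for infinitely many $i$, which is impossible.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T4}(i)]
By Theorem \ref{T3}(i) we need only treat $\Sigma_s(A)=\infty$. Take $\bj_i$ from Lemma \ref{best}, and put
\[
\theta_i=(w_1+\dots+w_i)^{-1/(m+s)},\qquad\delta_i=\theta_i/h_i .
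\]
Then $\theta_i\to0$. Since $m+s<n+1$, the Abel--Dini theorem gives $\sum\theta_i^{m+s}w_i=\infty$ and $\sum\theta_i^{n+1}w_i<\infty$.

By compactness there is a list $\Xi$ of unit vectors such that, for each neighbourhood of $\Xi$, the first series diverges over the $i$ with $\Xi(\delta_i)$ in that neighbourhood. Taking finite blocks of indices for shrinking neighbourhoods, we pass to a subsequence on which $\Xi(\delta_i)\to\Xi$ and the first series still diverges. Choose a slow sequence with $\sum\phi_i^{n+1-s}\theta_i^{m+s}w_i=\infty$. The step function $\psi$ of the scales $(\phi_i/e_i,\delta_i/C_0)$ satisfies \eqref{J}.

Let $Y\subset\R^n$ be a compact set on which $\tx\cdot\xi\ne0$ for all $\xi\in\Xi$. It is enough to show that the $\x\in Y$ with $\y(\x)\in W(\psi)$ form an $\Hs$-null set. Constants may depend on $Y$. For such an $\x$ and infinitely many $i$, there is $(q,\p,\z)\in\Lambda$ with
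\[
1\le q\le\phi_i/e_i,\qquad|q\x-\p|\le\delta_i,\qquad|\z|\le\delta_i .
\]
Let $i$ be large, and let $R\asymp q$ be the power of two with $R/2<|\hp|\le R$. Then $|\hp\cdot\xi|\gg R$ for all $\xi\in\Xi(\delta_i)$, so Lemma \ref{slab} gives
\begin{equation}\label{flat}
R\|A\bj\|\ll\delta_i|\bj|\qquad(\bj\in\mathcal J(R,\delta_i)).
\end{equation}
As $\theta_i,\phi_i\to0$, we have $\bj_i\in\mathcal J(R,\delta_i)$. Hence $Re_i\ll\delta_ih_i=\theta_i$.

It follows that $|\bj|\gg Re_i/\delta_i$ for every $\bj\in\mathcal J(R,\delta_i)$. For $|\bj|>h_i$ this is the inequality just proved. For $|\bj|\le h_i$ it follows from \eqref{flat} and $\|A\bj\|\ge e_i$. By Lemma \ref{count}, $\#\mathcal P(R,\delta_i)\ll R^{n+1-m}(\delta_i/e_i)^m$ for every $R$ that arises. So the $s$th powers of the radii of the relevant balls $B(\p/q,\delta_i/q)$ add up to
\[
\ll\sum_{R\ll\theta_i/e_i}R^{n+1-m-s}\delta_i^{m+s}e_i^{-m}\ll\theta_i^{n+1}w_i .
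\]
This is summable in $i$, and the Hausdorff--Cantelli lemma finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T4}(ii)]
Here $m\ge2$. We take $\Ln=\R^n\times\{\alpha\}$, with $\alpha\in\R^m$ built in the same way as Khintchine's singular vectors \cite{Kh}.

Let $\ell\subset\R^m$ be a rational affine line. Modulo $\Z^m$, the integer multiples of its points lie in finitely many circles. By the pigeonhole principle there is $c(\ell)>0$ such that
\[
\#\{1\le q\le Q:\|q\alpha'\|\le\delta\}\ge c(\ell)Q\delta-1\qquad(\alpha'\in\ell,\ 0<\delta\le1).
\]
Enumerate the rational hyperplanes $\Pi_1,\Pi_2,\dots$ of $\R^m$. Given a rational point $\alpha_i$, choose a rational line $\ell_i\ni\alpha_i$ not contained in $\Pi_i$, and a nonzero $\bj_i\in\Z^m$ with $\bj_i\cdot\alpha'\in\Z$ on $\ell_i$. Choose $T_i\ge T_{i-1}+1$ with $T_i\ge|\bj_i|$ and $\log T_i\ge1/c(\ell_i)$. Then choose a rational point $\alpha_{i+1}\in\ell_i\setminus\Pi_i$. If each $\alpha_{i+1}$ is close enough to $\alpha_i$, the limit $\alpha$ lies in no $\Pi_i$ and satisfies $|\alpha-\alpha_i|\le e^{-T_i}$ for all $i$. Since $\|\bj_i\cdot\alpha\|\le mT_ie^{-T_i}$, we have $\Sigma_s(A)=\infty$.

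Let $\psi$ satisfy \eqref{J}. Fix $\tau$ with $\frac{n+1-s}{m+s}<\tau<\frac{n+1-s}{n+1}$. Then $\psi(Q)>2Q^{-\tau}$ for infinitely many $Q$. Take such a $Q$, large, with $T_i\le Q<T_{i+1}$. We have $\alpha_{i+1}\in\ell_i$ and $|\alpha-\alpha_{i+1}|\le e^{-Q}$. So the set $\mathcal Q=\{q:\|q\alpha\|<\psi(q)\}$ has $\gg Q^{1-\tau}/\log Q$ elements up to $Q$. With $\varphi$ denoting Euler's function,
\[
\sum_{q\in\mathcal Q,\ q\le Q}(\varphi(q)/q)^nq^{n-s}\psi(q)^s\ge Q^{(1-\tau)(n+1-s)-\tau s-o(1)}\to\infty .
\]
We now argue on the fibre, as in \cite{RSS}. The Duffin--Schaeffer theorem (\cite{KM} for $n=1$, \cite{PV} for $n\ge2$) states that if $\sum_{q\in\mathcal Q}(\varphi(q)\Psi(q)/q)^n=\infty$, then almost every $\x\in\R^n$ has $\|q\x\|\le\Psi(q)$ for infinitely many $q\in\mathcal Q$. Apply it with $\Psi(q)=q(\psi(q)/2q)^{s/n}$. By Theorem \ref{MTP}, the $\x$ with $\|q\x\|\le\psi(q)/2$ for infinitely many $q\in\mathcal Q$ have full $\Hs$-measure. For these, $(\x,\alpha)\in W(\psi)$.
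\end{proof}

The remaining examples come from the parametric geometry of numbers. For a real $k\times m$ matrix $A'$ and $t\ge0$, let $\lambda_1(t),\dots,\lambda_{k+m}(t)$ be the successive minima of $\Z^k\times\Z^m$ for the norm
\[
(\mathbf q,\mathbf r)\mapsto\max\{e^{-t/k}|\mathbf q|,\ e^{t/m}|\mathbf qA'-\mathbf r|\}.
\]
A \emph{template} is a system of continuous piecewise linear functions $f_1\le\dots\le f_{k+m}$, with sum zero and slopes in $[-1/k,1/m]$, satisfying one further condition. On any interval where $f_v<f_{v+1}$, the sum $f_1+\dots+f_v$ must be convex, with slopes of the form $l/m-(v-l)/k$ for integers $l$ with $0\le l\le m$ and $0\le v-l\le k$. Das, Fishman, Simmons and Urba\'nski \cite{DFSU}, extending a theorem of Roy \cite{Roy}, proved that for every template there is $A'$ with $\log\lambda_i=f_i+O(1)$ for all $i$.

\begin{lemma}\label{tent}
Let $1\le v\le k$ and $l=\min\{v,m\}$. Let $f\ge0$ be continuous and vanish outside a sequence of disjoint bounded intervals tending to infinity. Suppose that on each interval $f$ first rises with slope $v/k$ and then falls with slope $(v-l)/k-l/m$. Then there is a $k\times m$ matrix $A'$ with
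\[
\lambda_i(t)\asymp e^{-f(t)/v}\quad(i\le v),\qquad\lambda_i(t)\asymp e^{f(t)/(k+m-v)}\quad(i>v).
\]
If $m/k\le\omega<\infty$ and $f(t)\le(k+m-v)\kappa t$ for all $t$, where $\kappa=(\omega/m-1/k)/(\omega+1)$, then $A'$ is of type $\omega$.
\end{lemma}

\begin{proof}
The displayed exponents form a template: their slopes are averages of the numbers $1/m$ and $-1/k$, and the first $v$ of them add up to $-f$. For the last claim, Mahler's theorem gives
\[
\max\{e^{t/k}\|A'\bj\|,\ e^{-t/m}|\bj|\}\gg1/\lambda_{k+m}(t)\gg e^{-\kappa t}\qquad(\bj\ne0).
\]
Choose $t$ with $|\bj|=ce^{(1/m-\kappa)t}$, where $c$ is a small constant. Then $\|A'\bj\|\gg e^{-(1/k+\kappa)t}$, and $1/k+\kappa=\omega(1/m-\kappa)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}(ii)]
If $\omega<\infty$, put $\sigma_i=(\omega+1-m)/m$. If $\omega=\infty$, the $\sigma_i$ will be large. In both cases the hypotheses give
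\begin{equation}\label{sig}
(1+\sigma_i)s>n,\qquad(1+\sigma_i)(n+1-s)\ge(d+1)/m .
\end{equation}
Adding these shows that $m\sigma_i>1$. Given $H_i>1$, define $P_i$ by $P_i^{n+1}H_i^{n-s-\sigma_is}=i^{-2}$. Put $G_i=i^2$ if $\omega<\infty$ and $G_i=i^2H_i^{n-s}$ if $\omega=\infty$. Choose $H_i\to\infty$ inductively, followed by $\sigma_i$ when $\omega=\infty$, so large that
\[
H_i>H_{i-1}^{m\sigma_{i-1}},\qquad P_i\ge G_i^{\,i},\qquad h(q)\ge G_i\ \text{ for }q\ge P_i/2 .
\]
Apply Lemma \ref{tent} with $k=v=1$ and the intervals $[\log H_i,m\sigma_i\log H_i]$, on which
\[
e^{f(t)}=\min\{e^t/H_i,\ H_i^{\sigma_i}e^{-t/m}\}.
\]
This gives a vector $\alpha\in\R^m$, and we take $\Ln=\R^n\times\{\alpha\}$. For finite $\omega$ the maximum of $f(t)/t$ is $(\omega-m)/(\omega+1)=m\kappa$. So $\Ln$ is of type $\omega$.

Let $i$ be large and drop the index. Put $\delta=PH^{-\sigma}$ and $Q=cP\delta^{-m}$, where $c$ is a small constant. By \eqref{sig} we have $\delta^{n+1}\le i^{-2}H^{-(n+1)/m}$. Hence $\delta^mH\to0$ and $Q\ge PH$.

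Write $Q=\mu e^t$ and $\delta=\mu e^{-t/m}$, so that $\mu^{m+1}=cP$. Then $e^{f(t)}=P/\mu$, and so
\[
\lambda_1(t)\asymp\mu/P,\qquad\lambda_2(t)\asymp c^{-1/m}\mu .
\]
Fix $c$ so that $\lambda_2(t)>\mu$. The integer solutions of $|q|\le Q$, $|q\alpha-\mathbf r|\le\delta$ are then multiples of one primitive vector, with multipliers $O(P)$. At the peak of $f$ in this interval, the first minimum is attained by a vector with $|q|\ll H$ and $|q\alpha-\mathbf r|\ll H^{-\sigma}$. As $P\to\infty$, this vector is one of the solutions. So the primitive vector has $|q|\ll H$.

Thus there are $O(P)$ integers $1\le q\le Q$ with $\|q\alpha\|\le\delta$, and all of them are $O(PH)$. For these $q$, the $s$th powers of the radii of the balls $B(\p/q,\delta/q)$ meeting a unit cube add up to
\[
\ll P(PH)^{n-s}\delta^s=i^{-2}.
\]
Pass to a subsequence with $Q_{i+1}\ge\frac32Q_i$, and let $\psi$ be the step function of the scales $(Q_i,\delta_i)$. The Hausdorff--Cantelli lemma gives $\Hs(W(\psi)\cap\Ln)=0$.

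On the other hand $Q\delta^{m-1}=cH^\sigma$ and $Q/\delta\ge H^{1+\sigma}$. Hence $M(Q,\delta)\asymp(Q\delta^{m-1})^{1/b}$, which is $\asymp H^{1+\sigma}$ for finite $\omega$ and $\asymp H^\sigma$ for $\omega=\infty$. In both cases
\begin{equation}\label{order}
Q_i\delta_i^dM(Q_i,\delta_i)^{n-s}\asymp G_i^{-1}=Q_i^{o(1)} .
\end{equation}
So each range $\frac23Q_i<q\le Q_i$ contributes $\gg1$ to the series weighted by $h$, and that series diverges.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C}]
In the first two cases let $s_0$ be the asserted value. A function of lower order $\tau$ satisfies $\psi(Q)=Q^{-\tau+o(1)}$ along a sequence of $Q$.

Suppose that $\tau<1/\omega$. Then $s_0>0$ and $\omega_{s_0}=1/\tau>\omega$. For $s$ slightly less than $s_0$ we have $\Sigma_s(A)<\infty$, and the ranges $Q/2<q\le Q$ show that \eqref{J} holds. Theorem \ref{T3} gives the lower bound. For the upper bound take $\psi(q)=q^{-\tau}$ and a badly approximable matrix $A$. Lemma \ref{count} gives $\#\mathcal P(R,CR^{-\tau})\ll_CR^{n+1-m\tau}$ for large $R$. Covering by balls of radius $O(R^{-1-\tau})$ bounds the dimension by $(n+1-m\tau)/(1+\tau)=s_0$.

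Suppose that $1/\omega\le\tau<1/m$. Then $s_0>nm/(\omega+1)$, and \eqref{JM} holds for $s$ slightly less than $s_0$. Theorem \ref{T2}(i) gives the lower bound. Also $s_0\le(n+1-m\tau)/(1+\tau)$, so that $\omega_{s_0}\le1/\tau\le\omega$. The construction for Theorem \ref{T2}(ii) with $s=s_0$ gives the upper bound, since by \eqref{order} its step function has lower order $\tau$.

Finally let $\tau\ge\max\{1/\omega,1/m\}$. If $\omega\ge m$, take $\Ln=\R^n\times\{\alpha\}$ with $\alpha$ badly approximable, and $\psi(q)=cq^{-\tau}$ with $c$ small.

If $\omega<m$, apply Lemma \ref{tent} with $k=n+1$ and $v=n$. Here $0\le(m+1)\kappa<n/(n+1)$. So we can arrange that $f(t)\le(m+1)\kappa t$, with equality at a sparse sequence of times $t_i$; if $\kappa=0$, take $f=0$. The resulting matrix $A$ is of type $\omega$. For small $c$ put
\[
Q_i=ce^{(1/(n+1)+\kappa)t_i},\qquad\delta_i=ce^{-(1/m-\kappa)t_i}\asymp Q_i^{-1/\omega}.
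\]
Since $\lambda_{n+1}(t_i)\asymp e^{\kappa t_i}$, the set $\mathcal P(Q_i,\delta_i)$ spans at most $n$ dimensions. Hence there is a unit vector $\xi_i$ with $\hp\cdot\xi_i=0$ on this set. Pass to a subsequence with $\xi_i\to\xi$, and choose a ball $B\subset[-1,1]^n$ on which $\tx\cdot\xi\ne0$.

Let $\psi$ be the step function of the scales $(Q_i/2,\delta_i/C_0)$. If $\x\in B$ and $\y(\x)\in W(\psi)$, then \eqref{transfer} gives $|\tx\cdot\xi_i|\le n\delta_i$ for infinitely many $i$, which is impossible. As $\psi$ has lower order $1/\omega$, the function $\min\{\psi(q),q^{-\tau}\}$ is as required.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Alvey} D. C. Alvey, \emph{A Khintchine type theorem for affine subspaces}, arXiv:2002.06221.
\bibitem{Ber} V. Beresnevich, \emph{Rational points near manifolds and metric Diophantine approximation}, Ann. of Math. 175 (2012), 187--235.
\bibitem{BD} V. Beresnevich and S. Datta, \emph{Rational points near manifolds and Khintchine theorem}, arXiv:2505.01227.
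\bibitem{BDV} V. Beresnevich, D. Dickinson and S. Velani, \emph{Measure theoretic laws for lim sup sets}, Mem. Amer. Math. Soc. 179 (2006).
\bibitem{BLVV} V. Beresnevich, L. Lee, R. C. Vaughan and S. Velani, \emph{Diophantine approximation on manifolds and lower bounds for Hausdorff dimension}, Mathematika 63 (2017); arXiv:1712.03761.
\bibitem{BV} V. Beresnevich and S. Velani, \emph{A mass transference principle and the Duffin--Schaeffer conjecture for Hausdorff measures}, Ann. of Math. 164 (2006), 971--992.
\bibitem{BY} V. Beresnevich and L. Yang, \emph{Khintchine's theorem and Diophantine approximation on manifolds}, Acta Math. 231 (2023).
\bibitem{Cassels} J. W. S. Cassels, \emph{An introduction to the geometry of numbers}, Springer, 1959.
\bibitem{DFSU} T. Das, L. Fishman, D. Simmons and M. Urba\'nski, \emph{A variational principle in the parametric geometry of numbers}, Adv. Math. 437 (2024); arXiv:1901.06602. Announced in arXiv:1704.05277, \S2.
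\bibitem{He} Y. He, \emph{A unified approach to mass transference principle and large intersection property}, Adv. Math. (2025); arXiv:2402.00513.
\bibitem{Huang} J.-J. Huang, \emph{Extremal affine subspaces and Khintchine--Jarn\'ik type theorems}, Geom. Funct. Anal. 34 (2024); arXiv:2208.04255.
\bibitem{HL} J.-J. Huang and J. J. Liu, \emph{Simultaneous approximation on affine subspaces}, Int. Math. Res. Not. (2021); arXiv:1811.06531.
\bibitem{Kh} A. Khintchine, \emph{\"Uber eine Klasse linearer diophantischer Approximationen}, Rend. Circ. Mat. Palermo 50 (1926), 170--195.
\bibitem{KM} D. Koukoulopoulos and J. Maynard, \emph{On the Duffin--Schaeffer conjecture}, Ann. of Math. 192 (2020), 251--307.
\bibitem{PV} A. D. Pollington and R. C. Vaughan, \emph{The $k$-dimensional Duffin and Schaeffer conjecture}, Mathematika 37 (1990), 190--200.
\bibitem{RSS} F. A. Ram\'irez, D. S. Simmons and F. S\"uess, \emph{Rational approximation of affine coordinate subspaces of Euclidean space}, Acta Arith. 177 (2017); arXiv:1510.05012.
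\bibitem{Roy} D. Roy, \emph{On Schmidt and Summerer parametric geometry of numbers}, Ann. of Math. 182 (2015), 739--786.
\end{thebibliography}

\end{document}
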